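\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\A}{\mathbb A}
\newcommand{\OO}{\mathcal O}
\newcommand{\Gg}{\mathcal G}
\newcommand{\Ii}{\mathcal I}
\newcommand{\Dd}{\mathcal D}
\newcommand{\ff}{\mathbf f}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\pf}{\mathrm{pf}}
\newcommand{\ad}{\mathrm{ad}}
\DeclareMathOperator{\Inv}{Inv}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}

\begin{document}

\title[A converse theorem for local models]{A converse to the Pappas--Zhu theorem\\ on local models of Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

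\begin{abstract}
Pappas and Zhu showed that the special fiber of a local model is a union of affine Schubert varieties, indexed by the admissible set. We prove a converse in which no fiber, coweight or level is prescribed. Consider a normal flat projective scheme with an action of an Iwahori group scheme of a simple group. Suppose that its special fiber consists of finitely many orbits, each with the stabilizers of a Schubert cell. If the special fiber is reducible, we show that the scheme is a local model. For unramified groups, the only other such schemes are the flag schemes of reductive models. In particular, admissible loci are the only reducible unions of Schubert varieties which can be smoothed equivariantly. The converse theorem holds for all primes and allows wild ramification.
\end{abstract}

\maketitle

{\footnotesize Key words: local model, admissible set, affine flag variety, equivariant degeneration.}
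\bigskip

\centerline{\sc Contents}
\medskip
\noindent\phantom{\S 1.} Introduction\\
\S 1. Preliminaries\\
\S 2. Varieties of Schubert type\\
\S 3. Fixed points and their moments\\
\S 4. Comparison with local models\\
\phantom{\S 1.} References

\section*{Introduction}

To a reductive group $G$ over a $p$-adic field, a parahoric group scheme $\Gg$ and a minuscule coweight $\mu$, one attaches a projective scheme $M_{\Gg,\mu}$, the local model. It is a $\Gg$-equivariant degeneration of the flag variety $X_\mu$. Pappas and Zhu constructed it for tamely ramified $G$. Their main structure theorem \cite[Theorem 0.1]{PZ}, which rests on \cite{Z1}, assumes $p\nmid|\pi_1(G_{\rm der})|$. It says that $M_{\Gg,\mu}$ is normal, and that its special fiber is the reduced union of the affine Schubert varieties indexed by the $\mu$-admissible set.

Their hypotheses have since been removed. For wild groups see \cite{Le,FHLR,AGLR,GL}; in bad characteristic the original construction has to be normalized \cite{HLR}. Local models are also known to be Cohen--Macaulay \cite{HR,FHLR,HSY}. These results all start from the pair $(\Gg,\mu)$. Here we ask which equivariant degenerations have a special fiber made of Schubert cells at all. We find that the minuscule coweight, the parahoric level and the admissible set are forced.

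Let $F$ be the completed maximal unramified extension of a finite extension of $\Q_p$, with residue field $k$. Let $G$ be a connected reductive group over $F$, let $\Ii$ be an Iwahori group scheme of $G$, and set $I=\Ii(\OO_F)$. Let $L/F$ be a finite extension with ring of integers $\OO$. A flat projective $\OO$-scheme $N$, with geometrically integral generic fiber and an action of $\Ii_\OO$, is said to be \emph{of Schubert type} if
\begin{itemize}
\item[(S)] $I$ has finitely many orbits on $N(k)$, and the stabilizer in $I$ of every point of $N(k)$ has the form $I\cap gIg^{-1}$ with $g\in G(F)$.
\end{itemize}
This condition concerns only the $I$-set $N(k)$. It says nothing about the closure relations between orbits, and it allows several orbits with the same stabilizers. Every local model $M_{\Gg,\mu}$ with $I\subset\Gg(\OO_F)$ satisfies it. Here and below, $\mu$ is a coweight of $G_\ad$ and local models are base changed to $\OO$. Our main result is the following.

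\begin{thm}\label{main}
Suppose that $G_\ad$ is $F$-simple, and let $N$ be a normal scheme of Schubert type. Then the generic fiber of $N$ is a flag variety $G_L/P$, and at least one of the following holds.
\begin{itemize}
\item[(a)] $N$ is equivariantly isomorphic to $M_{\Gg,\mu}$, for a minuscule $\mu$ and a parahoric $\Gg$ with $I\subset\Gg(\OO_F)$.
\item[(b)] The perfection of the special fiber of $N$ is a single affine Schubert variety, stable under a special parahoric subgroup.
\end{itemize}
If $G$ is split over $F$, then in case {\rm (b)} $N$ is a flag scheme $\Gg/\mathcal P$ of a reductive model $\Gg$ of $G$.
\end{thm}

Thus the conclusions of the Pappas--Zhu theorem hold for \emph{every} normal scheme of Schubert type with reducible special fiber. For groups that come from unramified groups over $p$-adic fields, the classification is complete. For ramified groups case (b) contains further schemes, which we do not list. An example is the splitting model of \cite{PR} at special level for a quadratic Weil restriction of ${\rm GL}_2$. Its special fiber is a Schubert surface in the full affine flag variety.

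The theorem gives a geometric characterization of admissible sets.

\begin{cor}\label{smoothing}
Suppose that $G_\ad$ is $F$-simple. Let $Z$ be a reducible finite union of Schubert varieties in a partial affine flag variety of $G$. Then $Z$ is equivariantly isomorphic to the perfected special fiber of a flat projective $\Ii_\OO$-scheme with geometrically integral generic fiber, for some $\OO$, if and only if it is equivariantly isomorphic to the admissible locus of a minuscule coweight at some parahoric level.
\end{cor}

The proof works factor by factor, and for general groups it gives the next statement. We write $\bar\mu$ for the Galois average of the dominant representative of $\mu$.

\begin{thm}\label{rigid}
Let $G$ be arbitrary and let $N$ be a normal scheme of Schubert type. Suppose that the same subgroups of $I$ occur as stabilizers in $N(k)$ and in $M_{\Gg,\mu}(k)$. Then $N\simeq M_{\Gg,\mu'}$ for a minuscule $\mu'$ with $\bar\mu'=\bar\mu$.
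\end{thm}

The closest earlier statement is a conjecture of He, Pappas and Rapoport \cite[Conjecture 2.13]{HPR}. It predicts that the local model is unique once $\Gg$, $\mu$, the generic fiber $X_\mu$ and a reduced special fiber with the points of the admissible locus are all given. This is the case $\mu'=\mu$ of Theorem \ref{rigid}. (Such a scheme is normal, and one can check after flat base change that an isomorphism of generic fibers extends.) A variant of the conjecture, which also involves the specialization map, is proved in \cite{AGLR}. The point of Theorem \ref{main} is that none of these data is given.

Let us describe the proof. After preliminaries in \S1, we show in \S2 that an irreducible projective variety whose orbits are Schubert cells is homeomorphic to a Schubert variety. In \S3 we use this to attach to each invariant curve in the special fiber a polytope in the apartment. Comparison with the generic fiber shows that the vertices of this polytope form a translate $\chi+W_0\nu$ of a Weyl group orbit. The main step, Proposition \ref{dichotomy}, says that either all the vectors $\nu$ agree, or all the centers $\chi$ are the same special vertex. In the first case the centers span the facet of $\Gg$, and $\nu$ gives the coweight. In \S4 we show that this coweight is minuscule and identify $N$ with the local model.

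Three of our tools are adapted from earlier work. The induction in \S2 imitates the Demazure resolution. Attracting fixed points are used as in the proofs of unibranchness in \cite{LLHLM} and \cite[\S2]{GL}. The final comparison is a variant of the Matsusaka--Mumford argument \cite{MM}.
\smallskip

\noindent{\bf Notations:} We write $\bar N$ for the special fiber of an $\OO$-scheme $N$, and $Y^\pf$ for the perfection of a $k$-scheme $Y$. Cohomology has coefficients in $\Q_\ell$, $\ell\neq p$; it is geometric for varieties over $L$, and Tate twists are ignored. References to \cite{PZ} follow the numbering of the arXiv version.

\section{Preliminaries}

\subsection{The apartment}

\subsubsection{}
Let $S$ be a maximal split torus of $G$ whose apartment contains the alcove $C$ of $I$. It extends to a split torus of $\Ii$, also denoted by $S$. Its centralizer $T$ is a maximal torus. Let $W_0$ be the relative Weyl group and $W$ the affine Weyl group. Taking a special vertex as origin, we identify the rational points of the reduced apartment with $V=X_*(S_\ad)\otimes\Q$. We fix a $W_0$-invariant inner product on $V$.

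There is a reduced root system $\Sigma$ such that the walls are the hyperplanes $a=n$, with $a\in\Sigma$ and $n\in\Z$. A point of $V$ is \emph{special} if every $a\in\Sigma$ is integral on it. Each of $V,\Sigma,W,C$ is a product of irreducible \emph{factors}, indexed by the $F$-simple factors of $G_\ad$. Fix a Weyl chamber $\Dd$, with positive roots $\Sigma^+$. For $\sigma\in W_0$, let $B_\sigma\supset T$ be the Borel subgroup whose roots are positive on $\sigma\Dd$.

Let $\alpha_i$ be the simple affine roots and $s_i$ the simple reflections. Let $q_i$ be the vertex of $C$ opposite to the wall $\alpha_i=0$. We regard $q_i$ and its images $wq_i$ as points of the factor of $V$ to which $i$ belongs. For $w\in W$, let $\Inv(w)$ be the set of affine roots $\beta$ which are positive on $C$ and negative on $wC$. Write $\dot\beta\in\Sigma$ for the gradient of $\beta$, and $n_a(w)$ for the number of $\beta\in\Inv(w)$ with $\dot\beta=\pm a$. Among the alcoves whose closure contains a given facet $\ff$, the one nearest to $C$ is the alcove $wC$ with
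\begin{equation}\label{nearest}
\Inv(w)=\{\beta : \beta>0\text{ on }C,\ \beta<0\text{ at some vertex of }\ff\}.
\end{equation}

\subsubsection{}\label{kinds}
For $y\in X_*(T_\ad)$ let $\bar y\in V$ be its Galois average, and let $\Lambda\subset V$ be the set of all $\bar y$. For $a\in\Sigma$ we have, see \cite{Ha},
\begin{equation}\label{ech}
a(\bar y)=\sum\nolimits_\alpha\langle\alpha,y\rangle ,
\end{equation}
where $\alpha$ runs over the absolute roots whose restriction to $S$ is a positive multiple of $a$.

Let $b$ be the indivisible relative root which is a positive multiple of $a$. If $2b$ is not a root, we say that all walls $a=n$ are of the \emph{first kind}. If $2b$ is a root, these walls are alternately jumps of the filtration of $U_b/U_{2b}$ (first kind) and of the filtration of $U_{2b}$ (second kind). In that case $a(\bar y)=2\sum_{\alpha|_S=b}\langle\alpha,y\rangle$. Moreover the factor has type $C$-$BC_n$: one wall of $C$ in it is of the second kind, and the opposite vertex is special \cite[1.15, 4.2]{Ti}.

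\subsection{Schubert varieties}

We refer to \cite{Z2,BS} and \cite[\S3]{AGLR} for Witt vector affine flag varieties.

\subsubsection{}\label{cells}
Let $\Fl$ be the neutral component of the affine flag variety of $\Ii$. Its $k$-points are the alcoves of the building, and we write $w$ for the point $wC$. The $I$-orbit $\Fl^\circ_w$ of $w$ is the perfection of an affine space. The torus $S$ acts on it with one weight for each $\beta\in\Inv(w)$, a positive multiple of $\dot\beta$. The stabilizer $I_w$ of $w$ has connected image in $\Ii_k$, and $I_v\subset I_u$ implies $\Inv(u)\subset\Inv(v)$.

The closure $\Fl_w=\bigcup_{v\le w}\Fl_v^\circ$ is the perfection of a normal projective variety. So is its image $\Fl^J_w$ in the partial flag variety $\Fl^J$, which parametrizes the facets of type $J$. Here $J$ is a set of indices for which $W_J=\langle s_j : j\in J\rangle$ is finite. We write $\Gr_i$ for the flag variety of the vertices conjugate to $q_i$.

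\subsubsection{}\label{levi}
For $a\in\Sigma$, let $S_a\subset S$ be the subtorus of codimension one killed by $a$, and let $H_a$ be its centralizer. Let $W_a\subset W$ be generated by the reflections in the walls $a=n$. It acts simply transitively on the strips between consecutive such walls, which are the alcoves of $H_a$. The fixed locus $(\Fl_w^\circ)^{S_a}$ is one orbit of the Iwahori subgroup $I\cap H_a(F)$, of dimension $n_a(w)$. It is the Schubert cell of $H_a$ given by the strip that contains $wC$. Its closure is the image of the corresponding Schubert variety of $H_a$, and the $S$-fixed points in this closure lie in $W_aw$.

\subsubsection{}\label{zs}
Let $s$ be a simple reflection with $sw<w$, and let $P_s=I\cup I\dot sI$. Then $\Fl_w$ is $P_s$-stable, with open orbit $P_sw=\Fl_w^\circ\cup\Fl_{sw}^\circ$. There is a $P_s$-equivariant map
\[
z_s:P_sw\longrightarrow P_s/I=(\PP^1)^\pf,\qquad z_s(w)=0,\quad z_s(sw)=\infty .
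\]
Here $I$ acts on $\PP^1$ by affine maps, and $\dot s$ acts by $z\mapsto{\rm const}/z$. The multiplication map $P_s\times^I\Fl_{sw}\to\Fl_w$ is birational, and its fibers are points or projective lines. It is an isomorphism if $s\not\le sw$.

\subsubsection{}
A \emph{variety of Schubert type} is a reduced projective $k$-scheme with an action of $\Ii_k$ whose $k$-points satisfy (S). Each orbit contains a unique $S$-fixed point. The stabilizer of this point is $I_w$ for a unique $w\in W$, which we call the \emph{type} of the point and of its orbit. Closures of one-dimensional orbits are called \emph{lines}. By \ref{cells}:
\begin{equation}\label{types}
\parbox{0.85\textwidth}{An equivariant map from an orbit of type $v$ to an orbit of type $u$ can exist only if $\Inv(u)\subset\Inv(v)$. If the two orbits have the same dimension, then $u=v$ and the map is bijective.}
\end{equation}
Since stabilizers are connected, the normalization of a variety of Schubert type is again of Schubert type.

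\subsection{Moments}

\subsubsection{}\label{nef}
Let $Y$ be a variety of Schubert type or a Schubert variety. The orbit closures form a basis of the homology of $Y$. Hence a class in $H^2(Y)$ is determined by its degrees on the lines, these degrees are arbitrary, and the class lifts to equivariant cohomology $H^2_S(Y)$. Every curve is rationally equivalent to an effective sum of lines \cite{Hi}. So a class with nonnegative (resp.\ positive) rational degree on all lines has the same property on all curves. In the first case we call it \emph{nef}.

Restrict $\xi\in H^2_S(Y)$ to a fixed point $x$. Using the inner product we obtain a vector $m_\xi(x)\in V\otimes\Q_\ell$, the \emph{moment} of $\xi$ at $x$. Let $\eta$ be a cocharacter of $S\cap G_{\rm der}$, and let $\gamma$ be the closure of a nontrivial $\eta$-orbit, with limits $x_0$ at $0$ and $x_\infty$ at $\infty$. We choose the sign of the moment so that
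\begin{equation}\label{flow}
(m_\xi(x_\infty)-m_\xi(x_0),\eta)\ \text{ is a positive multiple of }\ \xi\cdot\gamma .
\end{equation}

\subsubsection{}\label{theta}
Let $\theta_i$ be the equivariant class on the Schubert varieties in $\Fl$ which has degree zero on $\Fl_{s_j}$ for $j\ne i$, and has moments $q_i$ and $s_iq_i$ at $1$ and $s_i$. On each Schubert variety it is a positive multiple of the pull-back of an ample class from $\Gr_i$. We have
\[
m_{\theta_i}(w)=wq_i .
\]
Indeed, let $sw<w$. Then $\dot s$ acts on $\Fl_w$, and it acts trivially on $H^2(\Fl_w)$. So $m_{\theta_i}(su)$ is obtained from $m_{\theta_i}(u)$, for $u\le w$, by a fixed affine map with the same linear part as $s$. Taking $u=1$ identifies this map with $s$, and the formula follows by induction.

\subsection{Local models}

Let $\ff$ be a face of $C$, with parahoric group scheme $\Gg$. Let $\mu$ be a dominant minuscule coweight of $G_\ad$ defined over $L$. The geometric $T$-fixed points of $X_\mu$ correspond to the Weyl conjugates $y$ of $\mu$. We choose signs so that $y$ is the parabolic subgroup with the roots $\alpha$ such that $\langle\alpha,y\rangle\ge0$. We use only the following facts on local models.

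\begin{thm}[\cite{PZ,AGLR,GL}]\label{known}
The local model $M_{\Gg,\mu}$ is a normal flat projective $\Gg_\OO$-scheme with generic fiber $X_\mu$ and reduced special fiber. The perfection of its special fiber is equivariantly isomorphic to the admissible locus, the union of the closures of the $I$-orbits of the facets $\ff+\sigma\bar\mu$, $\sigma\in W_0$. The fixed point $y$ specializes to $\ff+\bar y$.
\end{thm}

See \cite[Theorems 1.2 and 6.16]{AGLR} and \cite[Corollary 1.4]{GL}. The last assertion follows by functoriality from the case of tori \cite[Proposition 21.3.1]{SW}; compare \cite[\S8.2]{PZ}.

\section{Varieties of Schubert type}

\begin{thm}\label{schubert}
Let $Y$ be an irreducible variety of Schubert type whose open orbit $O$ has type $w$. Then $Y^\pf$ is equivariantly isomorphic to $\Fl_w^J$, for some $J$ such that $w$ is minimal in $wW_J$.
\end{thm}

The proof takes up this section. We use induction on $n=\dim Y$, for all groups $G$ at once, and we may assume $n\ge1$.

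\subsection{A reduction}\label{reduction}

It is enough to extend the orbit map $\Fl_w^\circ\to Y^\pf$ to a morphism $f:\Fl_w\to Y^\pf$. To see this, let $J$ be the set of $j$ with $s_j\le w$ such that $f$ contracts $\Fl_{s_j}$. If $ws_j<w$, then $\Fl_w$ is a $\PP^1$-bundle with $\Fl_{s_j}$ as a fiber, so $j\notin J$. Hence $W_J$ is finite and $w$ is minimal in $wW_J$.

The pull-back under $f$ of an ample class is a positive combination of the $\theta_i$ with $s_i\le w$, $i\notin J$. So $f$ contracts the same curves as $\Fl_w\to\Fl_w^J$, a map with connected fibers. It therefore induces a finite map $\Fl^J_w\to Y^\pf$. This map is bijective by \eqref{types}, hence an isomorphism of perfect schemes.

In particular we may assume that $Y$ is normal.

\subsection{The boundary divisors}

\subsubsection{}\label{transversal}
Since $O$ is affine, $Y\setminus O$ has pure codimension one. Let $E$ be an orbit of dimension $n-1$, with fixed point $e$ and type $v$. Then $Y_E=O\cup E$ is open in $Y$, and it is smooth by normality and homogeneity. An equivariant map from $O^\pf$ to a perfect projective variety extends over the generic point of $E$, hence over all of $Y_E^\pf$. In particular the inverse of the orbit map extends to
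\[
r_E:Y_E^\pf\longrightarrow\Fl_w .
\]
We call $E$ \emph{standard} if $r_E(e)=v$. In that case $r_E$ is an isomorphism onto $\Fl_w^\circ\cup\Fl_v^\circ$, by Zariski's main theorem. So $E$ and $\Fl_v$ define the same valuation, and there is at most one standard orbit of each type.

The $S$-fixed locus of $Y_E$ is smooth and finite. Hence $S$ acts nontrivially on the normal line of $E$ at $e$. Let $S'$ be the subtorus of codimension one which acts trivially on it. The component of $Y_E^{S'}$ through $e$ is smooth and is not contained in $E$. So $O^{S'}$ has positive dimension, $S'=S_a$ for some $a\in\Sigma$, and this component is $O^{S_a}\cup E^{S_a}$. One of the two Bia\l ynicki-Birula cells of $e$ in this component is not contained in $E$. We thus find a complete curve $\gamma_E\subset Y_E^{S_a}$, the closure of an $S$-orbit in $O$, which joins $w$ to $e$.

\begin{prop}\label{standard}
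Every orbit of dimension $n-1$ is standard. If $s$ is simple and $sw<w$, then exactly one such orbit $D$ has type $sw$, and the type $v$ of any other one satisfies $sv<v$.
\end{prop}

\begin{proof}
\emph{Step 1.} Fix $s$. The map $z_s$ extends over each $Y_E$, and $z_s(e)$ is $0$ or $\infty$.

Suppose $z_s(e)=\infty$. A general point $x\in\gamma_E$ has $z_s(x)\ne0$, so it lies in $(\dot s\Fl_w^\circ)^{S_a}$. All weights of this affine space lie on one ray, so its origin $sw$ is in the closure of $Sx$. Hence $r_E(e)=sw$. By \eqref{types}, $v=sw$ and $E$ is standard. As $z_s$ has a pole somewhere, there is exactly one such orbit $D$. The function $z_s$ is regular on $(Y\setminus\bar D)^\pf$.

\emph{Step 2.} From now on let $E\ne D$. Then $z_s$ maps $E$ to $\A^1=\Fl_s^\circ$, so $sv<v$. By induction $\bar E^\pf$ is a Schubert variety. It contains an orbit of type $sv$, along which $z_s|_E$ has a pole. This orbit must lie in $\bar D$. By induction applied to $\bar D$ we get $sv\le sw$, hence $v\le w$. So $v=s_\beta w$ for some $\beta\in\Inv(w)$.

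\emph{Step 3. We have $\dot\beta=\pm a$.} Otherwise choose a cocharacter $\eta$ of $S_a$ with $\dot\beta(\eta)>0$. The number of positive weights of $\eta$ on the tangent space of $Y_E$ is constant along $\gamma_E$, and $\eta$ acts trivially on the normal line at $e$. So $\Inv(w)$ and $\Inv(v)$ contain equally many roots $\alpha$ with $\dot\alpha(\eta)>0$.

Let $\alpha\in\Inv(v)\setminus\Inv(w)$. Then $s_\beta\alpha$ is negative on $wC$, where $\alpha$ is positive. So $s_\beta\alpha=\alpha+j\beta$ with $j>0$. This root lies in $\Inv(w)\setminus\Inv(v)$ and is different from $\beta$. We obtain an injection $\Inv(v)\to\Inv(w)\setminus\{\beta\}$ which does not decrease the value of the gradient on $\eta$. This is a contradiction.

\emph{Step 4.} Suppose $n_a(w)<n$. The closure $Y'$ of $O^{S_a}$ contains $e$, and it is of Schubert type for $H_a$. By induction, the orbit map extends to a morphism $f'$ from a Schubert variety of $H_a$ to $Y'^{\,\pf}$. This morphism sends the strip containing $vC$ to $e$. Wherever $r_E\circ f'$ is defined, it is the map of \ref{levi}, since this is true on the open cell. So $r_E(e)$ is the element of $W_aw$ which lies in the strip of $vC$. By Step 3 this element is $v$.

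\emph{Step 5.} It remains to treat $n_a(w)=n\ge2$. Then $w$ lies in an infinite dihedral factor of $W$. All orbits $E\ne D$ have the same type $v$, obtained from $w$ by deleting the last letter. Let $s_i$ be the last letter of $v$. It is not the last letter of $sw$.

Let $\zeta\in H^2(Y)$ be the nef class of degree $1$ on the lines of type $s_i$ and of degree $0$ on the other lines. Its pull-back to $\Fl_{sw}$ is a multiple of $\theta_i$, and $\Fl_{sw}\to\Gr_i$ is not generically finite. Hence $\zeta^{n-1}\cdot\bar D=0$. Its pull-back to $\Fl_v$ is a positive multiple of $\theta_i$, by \ref{reduction}, and $\Fl_v^\circ\to\Gr_i$ is injective. Hence
\begin{equation}\label{big}
\zeta^{\dim Z}\cdot Z>0\quad\text{for every subvariety $Z\subset\bar E$ which meets $E$.}
\end{equation}

We have $\zeta|_O=0$. So on a smooth projective variety mapping to $Y$ with image meeting $O$, the class $\zeta$ is a $\Q_\ell$-combination of divisors. As its degrees on curves are rational, it is numerically a nef $\Q$-divisor there.

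The closures of the fibers of $z_s|_O$ are rationally equivalent to multiples of $\bar D$. So $\zeta^{n-1}$ vanishes on them, and they cover $O$. By Kodaira's lemma on an alteration of $Y$ \cite{dJ}, $\zeta$ is not big. Thus $\zeta^n=0$. Write
\[
\zeta\cap[Y]=b[\bar D]+\sum\nolimits_{E\ne D}b_E[\bar E].
\]
On the smooth variety $Y_E$ we have $\zeta=b_E[E]$. So $b_E=(\zeta\cdot\gamma_E)/(E\cdot\gamma_E)\ge0$. Now $0=\zeta^n=\sum b_E\,\zeta^{n-1}\cdot\bar E$, and \eqref{big} gives $\zeta\cdot\gamma_E=0$ for every $E\neq D$.

Fix $E$ and set $\gamma=\gamma_E$. We claim that a translate $\gamma'=g\gamma$, $g\in I$, which meets $\gamma$ at a point $x\in O$ is equal to $\gamma$. Suppose not. Since stabilizers are connected, there is an irreducible curve $R\subset\Ii_k$ through $1$ with $Rx$ dense in $\gamma$. The closure $Q$ of $R\gamma'$ contains $\gamma$ and $\gamma'$, so it is a surface. Take a smooth projective model of $R\times\gamma'$ which maps to $Q$. On it, $\zeta$ has degree zero on a general fiber $\Phi$ over $R$, and on a section $\Phi_0$ which maps to $\gamma$. Since $(\Phi_0+j\Phi)^2>0$ for large $j$, the Hodge index theorem shows that $\zeta$ is numerically trivial on $Q$. But $Q\cap O$ is affine, so $Q\setminus O$ contains a curve through $e$. This curve lies in $\bar E$ and contradicts \eqref{big}.

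By the claim, every $g\in I$ with $gw\in\gamma$ preserves $\gamma$, and therefore fixes $e$. So $\gamma\cap O\subset I_vw$. It follows that $r_E(\gamma)$ is the projective line of alcoves through the common panel of $vC$ and $wC$. Hence $r_E(e)=v$.
\end{proof}

\subsection{End of the proof of Theorem \ref{schubert}}

\subsubsection{}
Keep $s$ and $D$. We first show that the birational action of $P_s$ on $Y^\pf$ is by automorphisms. It is enough to consider $\dot s$. By Proposition \ref{standard}, $\dot s$ acts on $Y_D^\pf=P_sw$, and it preserves the valuation of each $E\ne D$ up to a positive factor. This factor is $1$, because $\dot s^2\in I$.

Let $z\in k(Y)$ be a $p$-power of $z_s$. Since $O$ is an affine space, $Y$ has an ample divisor of the form
\[
A=b\cdot{\rm div}_\infty(z)+\sum\nolimits_{E\ne D}b_E\bar E .
\]
The maps $\phi\mapsto z^{jb}\,\dot s^*\phi$, in degree $j$, form an automorphism of the perfection of $\bigoplus_jH^0(Y,jA)$. So $\dot s$ is an automorphism of $Y^\pf$.

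\subsubsection{}
By induction we have $f':\Fl_{sw}\to\bar D^\pf$. Set $Z=P_s\times^I\Fl_{sw}$, with its maps $\pi:Z\to\Fl_w$ and $\rho:Z\to(\PP^1)^\pf$. The formula $h(g,x)=gf'(x)$ defines a $P_s$-equivariant morphism $h:Z\to Y^\pf$. Indeed, over $\A^1$ it is composed of $f'$, $\dot s$ and the action of $\Ii_k$, and the translate of this chart by $\dot s$ covers the rest. The map $h$ is birational and $Y$ is normal, so its fibers are connected. We must show that $h$ factors through $\pi$, and we may assume $s\le sw$.

In $H^2(Z)$ write $h^*A=\sum c_i\pi^*\theta_i+c\,\rho^*\OO(1)$. Restriction to $\Fl_{sw}$ gives $c_i\ge0$, and restriction to the line $\pi^{-1}(1)$ gives $c\ge0$. If $c=0$, then $h$ contracts the fibers of $\pi$ and we are done.

Suppose $c>0$. Then $\rho$ is constant on the fibers of $h$. It induces a $P_s$-equivariant map $\rho:Y(k)\to\PP^1(k)$ which sends $\bar D$ to $\infty$. A reduced word for $sw$ has a final segment $u$ beginning with $s$, and $\bar D$ contains an orbit of type $u$. Choose a point $x$ in this orbit at which its own function $z_s$ (see \ref{zs}) has the value $1$.

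Let $g\in I$ fix $\dot sx$. Then $\dot s^{-1}g\dot s$ fixes $0\in\PP^1$, and it also fixes $x$ and hence $\rho(x)=\infty$. So it lies in $I$, and then it fixes $z_s(x)=1$. It follows that the stabilizer of $\dot sx$ in $I$ acts trivially on $\PP^1$. But by (S) this stabilizer contains a conjugate of $S(\OO_F)$. This contradiction proves Theorem \ref{schubert}. \qed

\section{Fixed points and their moments}

In this section $G$ is arbitrary, and $N$ is a normal scheme of Schubert type with generic fiber $X$ of dimension $d$. Since $N$ is normal, an ample line bundle on it can be $S$-linearized. So $N$ is covered by $S$-stable affine open subschemes. A regular cocharacter $\eta$ of $S\cap G_{\rm der}$ has the same fixed points on $\bar N$ as $S$.

\subsection{The generic fiber}

Let $N'\subset N$ be an $S$-stable closed subscheme, flat over $\OO$, with geometrically integral generic fiber. A fixed point $x\in\bar N'$ is a \emph{sink} of $\bar N'$ for $\eta$ if no other $x'\in\bar N'$ satisfies $\lim_{t\to0}\eta(t)x'=x$.

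\begin{lemma}\label{sink}
A sink $x$ is the specialization of an $\eta$-fixed point $y\in N'(L)$. Moreover, $\eta(t)$ contracts an affine neighborhood of $y$ in $N'_L$ to $y$ as $t\to\infty$.
\end{lemma}

\begin{proof}
Let $\Spec A$ be a stable affine neighborhood of $x$ in $N'$. Grade the domain $A$ so that $\phi(\eta(t)x')=t^j\phi(x')$ for $\phi\in A_j$. Suppose $A_{>0}\ne0$. Then $\Proj A_{\ge0}\to\Spec A_0$ is proper and dominant, hence surjective. So there is a point $x'$, with the same image in $\Spec A_0$ as $x$, at which a function of positive degree is nonzero. All functions of negative degree vanish at $x'$, since otherwise an invariant function would separate $x'$ from $x$. Hence $\eta(t)x'\to x$ as $t\to0$, a contradiction.

So $A_{>0}=0$, and $\Spec A_0$ is the fixed locus. It is integral and flat, with finite nonempty special fiber. Thus $A_0[1/p]$ is a finite extension of $L$, and geometric integrality gives $A_0=\OO$.
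\end{proof}

\begin{prop}\label{flag}
We have $X=G_L/P$ for a parabolic subgroup $P$. Let $y_\sigma\in X$ be the point fixed by $B_\sigma$, and let $x_\sigma\in\bar N$ be its specialization. Then $\bar N$ has no sink for $\eta\in\sigma\Dd$ other than $x_\sigma$. Every open orbit in $\bar N$ contains one of the points $x_\sigma$.
\end{prop}

\begin{proof}
Let $O\subset\bar N$ be an open orbit, of type $w$. Its fixed point $x$ is a sink for every regular $\eta$ which points from $C$ to $wC$. Say $\eta\in\sigma\Dd$, and take $y$ as in Lemma \ref{sink}. It is the limit of a general point of $X$, so it is fixed by $T$. For $u$ in the unipotent radical of $B_\sigma$ we have $\eta(t)uy\to y$ as $t\to0$, which forces $uy=y$. So $G_Ly$ is a flag variety. The special fiber of its closure contains $O$, so it has dimension $d$ and equals $X$. The other assertions now follow from Lemma \ref{sink}.
\end{proof}

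\subsubsection{}\label{slice}
Let $w_\sigma$ be the type of $x_\sigma$. For $a\in\Sigma$ consider the flag variety $X'=H_ay_\sigma$, which contains $y_{s_a\sigma}$, and let $N'$ be its closure. The scheme $\bar N'$ is connected, and it is a union of cells $O^{S_a}$ as in \ref{levi}. The fixed point of a cell which is open in $\bar N'$ is a sink for $\eta\in\sigma\Dd$ or for $\eta\in s_a\sigma\Dd$. So, by Lemma \ref{sink}, the only possible irreducible components of $\bar N'$ are the closures of the cells through $x_\sigma$ and $x_{s_a\sigma}$. Both of these cells lie in $\bar N'$. In particular $n_a(w_\sigma)\le\dim X'$.

\subsection{The polytope of a line}

By Theorem \ref{schubert}, each orbit closure in $\bar N$ contains a single $I$-fixed point. As $\bar N$ is connected, the same is true of $\bar N$. Let $c\subset\bar N$ be a line, of type $s_i$. Let
\[
\xi_c\in H^2_S(\bar N)=H^2_S(N)
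\]
be the class which restricts to $\theta_i$ on $c$ and has degree zero on all other lines. The equality of the two groups is proper base change. Write $m_c$ for the moment of $\xi_c$. Let $x$ be a fixed point of type $w$. By Theorem \ref{schubert}, \ref{theta} and \eqref{nearest},
\begin{equation}\label{alternative}
m_c(x)=wq_i\ne q_i\ \text{ if }c\subset\overline{Ix},\qquad m_c(x)=q_i\ \text{ otherwise},
\end{equation}
\begin{equation}\label{inv}
\Inv(w)=\{\beta : \beta>0\text{ on }C,\ \beta(m_c(x))<0\text{ for some line }c\}.
\end{equation}
In \eqref{inv} and below, a root is compared only with the lines in its own factor.

\begin{lemma}\label{polytope}
There are $\chi_c$ and $\nu_c$ in the factor of $V$ containing $q_i$, with $\nu_c$ dominant and nonzero, such that:
\begin{itemize}
\item[(i)] $m_c(x_\sigma)=\chi_c+\sigma\nu_c$ for all $\sigma\in W_0$, and every value of $m_c$ lies in the convex hull of these points;
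\item[(ii)] at least one of $\chi_c$ and $\nu_c$ is special;
\item[(iii)] $\chi_c$ is a vertex of $C$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The moment of $\xi_c$ at $x_\sigma$ equals its moment at $y_\sigma$. The normalizer of $S$ acts trivially on $H^2(X)$. So the moments on $X$ are equivariant for an affine action of $W_0$ with the standard linear part. The group $W_0$ is finite, so this action has a fixed point $\chi_c$. This gives the formula. By \eqref{alternative}, $\chi_c$ and $\nu_c$ are rational and lie in the factor of $q_i$.

Let $\eta\in\sigma\Dd$. From every fixed point other than $x_\sigma$, an $\eta$-orbit leads to another fixed point. By \eqref{flow}, each $(m_c,\eta)$ does not decrease along this orbit, and their sum over all $c$ increases strictly. So we reach $x_\sigma$ after finitely many steps. Thus $(m_c,\eta)$ is maximal at $x_\sigma$, and
\begin{equation}\label{strict}
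x_\sigma\text{ is the only fixed point at which }\textstyle\sum_c(m_c,\eta)\text{ is maximal.}
\end{equation}
This proves the assertion on the convex hull, and it shows that $\nu_c$ is dominant. As $m_c$ is not constant, $\nu_c\ne0$.

(ii) Take $N'$ as in \ref{slice}. By \ref{levi}, the values of $m_c$ on an irreducible component of $\bar N'$ lie in one $W_a$-orbit. As $\bar N'$ is connected, $m_c(x_{s_a\sigma})\in W_am_c(x_\sigma)$. Hence
\[
a(\chi_c)-a(\sigma\nu_c)\equiv\pm\bigl(a(\chi_c)+a(\sigma\nu_c)\bigr)\pmod{2\Z}.
\]
So for all $a$ and $\sigma$, one of $a(\chi_c)$ and $a(\sigma\nu_c)$ is an integer. The short roots of the factor form one $W_0$-orbit and generate its root lattice. If $\chi_c$ is not special, some short root is not integral on $\chi_c$. Then all short roots are integral on $\nu_c$, so $\nu_c$ is special.

(iii) The point $\chi_c+\nu_c$ is a vertex, so $\chi_c$ is a vertex by (ii). For $j$ in the same factor, the extreme values of $\alpha_j\circ m_c$ have the form $\alpha_j(\chi_c)\pm h$ with $h>0$. Suppose $\alpha_j(\chi_c)<0$, and let the minimum be attained at $x$, of type $w$. Then $m_c(x)=wq_i$ and $s_jw<w$. So $s_jwq_i$ is also a value of $m_c$. At this point $\alpha_j$ equals $h-\alpha_j(\chi_c)$, which exceeds the maximum. This contradiction shows that $\chi_c\in\bar C$.
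\end{proof}

\subsection{Translations and rotations}

\begin{prop}\label{dichotomy}
For the lines $c$ in a given factor, at least one of the following holds:
\begin{itemize}
\item[(T)] the vectors $\nu_c$ are all equal, and special;
\item[(R)] the vertices $\chi_c$ are all equal, and special.
\end{itemize}
\end{prop}

We work in the given factor, and begin with the main point.

\begin{lemma}\label{pair}
If $\chi_c\ne\chi_{c'}$, then $\nu_c=\nu_{c'}$.
\end{lemma}

\begin{proof}
Write $\chi,\nu,\xi$ for the data of $c$, let $s_i$ be its type, and put $m(\sigma)=\chi+\sigma\nu$. Use primes for $c'$. Set $\epsilon=\chi'-\chi$ and $\delta=\nu'-\nu$, and suppose $\delta\ne0$. The orbit $W_0\epsilon$ spans the factor affinely. So the function
\[
|m'(\sigma)-m(\sigma)|=|\sigma^{-1}\epsilon+\delta|
\]
of $\sigma$ is not constant. Call $\sigma$ \emph{bad} if the value differs from $|q_{i'}-q_i|$. Then bad elements exist. By \eqref{alternative}, a bad $\sigma$ satisfies exactly one of the equations $m(\sigma)=q_i$ and $m'(\sigma)=q_{i'}$.

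\emph{Step 1. If $\sigma$ is bad and $m(\sigma)=q_i$, then $q_i=\chi'$.} Since $\nu\neq0$, we have $q_i\ne\chi$. Suppose that also $q_i\ne\chi'$. Then $s_i$ fixes $\chi$ and $\chi'$. Let $\sigma_1$ be the product of the linear part of $s_i$ with $\sigma$. We have $m(\sigma_1)=s_im(\sigma)$ and $m'(\sigma_1)=s_im'(\sigma)$. So $\sigma_1$ is bad and $m(\sigma_1)\ne q_i$, whence $m'(\sigma)=s_iq_{i'}$. This point is not $q_{i'}$, so $i'=i$. Then $\dot\alpha_i(\sigma\nu)>0>\dot\alpha_i(\sigma\nu')$. This is impossible, because $\nu$ and $\nu'$ are both dominant.

\emph{Step 2. Reduction to type $A$.} By symmetry we may fix a bad $\sigma$ with $m(\sigma)=q_i=\chi'$, that is, $\sigma\nu=\epsilon$. Suppose that some bad $\sigma_2$ had $m'(\sigma_2)=q_{i'}$. Step 1 would give $q_{i'}=\chi$ and $|\nu'|=|\epsilon|$. Then $|m'(\sigma)-m(\sigma)|=|\nu'|=|q_{i'}-q_i|$, although $\sigma$ is bad. So every bad $\sigma_2$ satisfies $\sigma_2^{-1}\epsilon=\nu$.

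The linear form $(\,\cdot\,,\delta)$ is therefore constant on $W_0\nu\setminus\{\nu\}$, and it has a different value at $\nu$. By $W_0$-symmetry, no point of $W_0\nu$ lies in the affine span of the others. So $W_0\nu$ is the vertex set of a simplex. Reflections act on it by transpositions, so the factor is of type $A$ and all its vertices are special. Also $\delta$ is orthogonal to the face opposite to $\nu$, so $\nu'=j\nu$ for some $j$. Let $\tilde a$ be the highest root. Then $\tilde a(\nu)=1$, and $j=\tilde a(\nu')$ is an integer with $j\ge2$.

\emph{Step 3.} Put $a=\sigma\tilde a$, and use the coordinate $a-a(\chi)$. In this coordinate $C$ lies in $(0,1)$, and
\[
m(\sigma)=1,\qquad m'(\sigma)=1+j,\qquad m(s_a\sigma)=-1,\qquad m'(s_a\sigma)=1-j .
\]
Take $X'$ and $N'$ as in \ref{slice}, and set $r=\dim X'$. Let $Y_+$ and $Y_-$ be the closures in $\bar N'$ of the cells through $x_\sigma$ and $x_{s_a\sigma}$. By \eqref{inv}, $r\ge\dim Y_+\ge j$.

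By \eqref{alternative}, $\xi$ vanishes in $H^2(Y_+)$, so $m_c$ is constant on $Y_+$. Hence $x_{s_a\sigma}\notin Y_+$, and $Y_-$ is a component of $\bar N'$. So $w_{s_a\sigma}C$ lies in the strip $(-r,1-r)$. It has the vertex $m(s_a\sigma)$, so $r\le2$. We conclude that $r=j=2$.

Counting walls, we see that $Y_+$ has two-dimensional image in $\Gr_{i'}$, while $Y_-$ has one-dimensional image in $\Gr_i\times\Gr_{i'}$. Intersection numbers are constant in the flat family $N'$. So on the smooth surface $X'$ the nef classes $\xi,\xi'$ satisfy $\xi'^2>0$ and $\xi\cdot\xi'=0$. By the Hodge index theorem $\xi=0$ in $H^2(X')$. This contradicts $m(\sigma)\ne m(s_a\sigma)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{dichotomy}]
By Lemma \ref{pair}, either all the $\chi_c$ or all the $\nu_c$ are equal. In rank one all vertices are special, and we are done. So assume that the rank is at least two. Then a nonzero vector has at least three $W_0$-conjugates. By \eqref{alternative}, for any two lines $c,c'$ there is therefore a $\sigma$ such that $m_c(x_\sigma)$ and $m_{c'}(x_\sigma)$ are both vertices of $w_\sigma C$.

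We also use the following remark. If two points of a closed alcove differ by a nonzero special vector $\epsilon$, then they are special. Indeed, every root with $a(\epsilon)\ne0$ is integral on both points, and these roots generate the root lattice.

Suppose that all $\nu_c$ equal $\nu$, and that $\chi_c\ne\chi_{c'}$ for two lines. If one of these vertices is not special, then $\nu$ is special by Lemma \ref{polytope}. Otherwise the remark shows that $\chi_c+\sigma\nu$ is special, and again $\nu$ is special. So (T) holds.

Suppose that all $\chi_c$ equal a vertex $\chi$ which is not special. Then all $\nu_c$ are special, and the points $\chi+\sigma\nu_c$ are not. The remark shows that the $\nu_c$ are equal, so (T) holds. The remaining case is (R).
\end{proof}

\subsection{The map to the affine flag variety}

\subsubsection{}
We say that $\sigma$ is \emph{opposite to $C$ at $\chi_c$} if, in the factor of $c$, the chamber $\sigma\Dd$ lies in the cone spanned by $\chi_c-C$. Such $\sigma$ exist, because the closure of this cone is a union of closed chambers.

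For every $\sigma$, the points $m_c(x_\sigma)$ in a given factor lie in one closed alcove. In case (T) they lie in a translate of $\bar C$. In case (R), first take $\sigma$ opposite to $C$ at the common vertex. Then none of the points lies in $\bar C$, and \eqref{alternative} applies. For other $\sigma$, apply the stabilizer of the special vertex in $W$.

So the points $m_c(x_\sigma)$ span a facet $\ff_\sigma$. In each factor without lines we let $\ff_\sigma$ be a fixed face of $C$, chosen arbitrarily. The type $J$ of $\ff_\sigma$ does not depend on $\sigma$.

\begin{cor}\label{psi}
There is a finite equivariant morphism $\psi:\bar N^\pf\to\Fl^J$ with $\psi(x_\sigma)=\ff_\sigma$, which is a closed immersion on each irreducible component. For every line $c$ of type $s_i$ and every fixed point $x$ of type $w$, we have $m_c(x)=wq_i$.
\end{cor}

\begin{proof}
By \eqref{nearest} and \eqref{inv}, $w_\sigma C$ is the alcove nearest to $C$ whose closure contains $\ff_\sigma$. Hence $m_c(x_\sigma)=w_\sigma q_i$ for all $c$. By \eqref{alternative}, the line $c$ lies in $\overline{Ix_\sigma}$ exactly when $s_i\le w_\sigma$. So Theorem \ref{schubert} identifies the perfection of $\overline{Ix_\sigma}$ with $\Fl^J_{w_\sigma}$, and $\xi_c$ with $\theta_i$. These identifications preserve types, so they agree on common points. Their graphs form a closed subset which maps bijectively to $\bar N$. This defines $\psi$.
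\end{proof}

\subsubsection{}
For $a\in\Sigma$, set $\varepsilon_c(a)=1$ if $a(\chi_c)$ is an integer and $a>a(\chi_c)$ on $C$. Set $\varepsilon_c(a)=0$ otherwise. By \eqref{inv} and Lemma \ref{polytope}(ii), for $a\in\Sigma^+$ we have
\begin{equation}\label{count}
n_{\sigma a}(w_\sigma)=\max\Bigl(0,\ \max_c\bigl(\lceil a(\nu_c)\rceil-\varepsilon_c(\sigma a)\bigr)\Bigr).
\end{equation}
If $\sigma$ is opposite to $C$ at $\chi_c$, then $\varepsilon_c(\sigma a)=0$ for all $a\in\Sigma^+$. By Proposition \ref{flag}, $d$ is the largest of the lengths $\ell(w_\sigma)$.

\section{Comparison with local models}

We keep the notation of \S3.

\subsection{The closure of the diagonal}

\begin{lemma}\label{graph}
Let $M$ be a normal flat projective $\Ii_\OO$-scheme with generic fiber $X$. Let $\psi:\bar N^\pf\to\bar M^\pf$ be finite, surjective and equivariant, and suppose that $y_\sigma$ specializes to $\psi(x_\sigma)$ in $M$ for all $\sigma$. Let $\theta$ be an ample class on $M$, and let $\xi\in H^2(N)=H^2(\bar N)$ be $\psi^*\theta$. Then $\xi^d=\theta^d$ on $X$. If $\xi=\theta$ in $H^2(X)$, then the identity of $X$ extends to an isomorphism $N\simeq M$.
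\end{lemma}

\begin{proof}
Let $\Gamma\subset N\times_\OO M$ be the closure of the diagonal of $X$. Its special fiber $\bar\Gamma$ has pure dimension $d$, is $I$-stable, and contains the points $(x_\sigma,\psi(x_\sigma))$. By Proposition \ref{flag} it contains the graph of $\psi$. Write $[\bar\Gamma]=Z_0+Z_1$, where $Z_0$ collects the components which lie in this graph.

As $N$ and $M$ are normal, the projections from $\Gamma$ are isomorphisms over the generic points of $\bar N$ and $\bar M$. The graph of $\psi$ covers these points. So each component of $Z_1$ has image of dimension $<d$ in both $\bar N$ and $\bar M$. Since $\xi=\theta$ on the graph, we get
\[
\xi^d\cdot X=\xi^d\cdot Z_0=\theta^d\cdot Z_0=\theta^d\cdot X .
\]
If $\xi=\theta$ on $X$, then
\[
(\xi+\theta)^d\cdot[\bar\Gamma]=2^d\,\theta^d\cdot X=(\xi+\theta)^d\cdot Z_0 .
\]
A multiple of $\xi+\theta$ is an ample class on $\bar N\times\bar M$, so $Z_1=0$. Thus $\Gamma$ is finite and birational over both $N$ and $M$, and therefore isomorphic to both.
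\end{proof}

\subsection{The coweight}

\begin{prop}\label{ismodel}
Suppose that in each factor with lines, either {\rm (R)} fails, or the $\nu_c$ are all equal to one element of $\Lambda$. Let $\nu\in V$ have the common value of the $\nu_c$ as its component in each factor with lines, and component $0$ in the other factors. Let $\ff$ be the face of $C$ with $\ff_\sigma=\ff+\sigma\nu$, and let $\Gg$ be its parahoric group scheme. Then $N\simeq M_{\Gg,\mu}$ for a minuscule $\mu$ with $\bar\mu=\nu$.
\end{prop}

\begin{proof}
\emph{Step 1. The generic fiber.} Let $P\supset B_1$ be the stabilizer of $y_1$. Let $\mu$ be the sum of the fundamental coweights of the simple absolute roots outside the Levi subgroup of $P$. It is defined over $L$. We show that $\mu$ is minuscule and that $\bar\mu=\nu$.

Choose $\sigma$, factor by factor, to be opposite to $C$ at one of the $\chi_c$. By \eqref{count}, $n_{\sigma a}(w_\sigma)=a(\nu)$ for all $a\in\Sigma^+$, and no $w_{\sigma'}$ is longer than $w_\sigma$. Hence
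\[
d=\ell(w_\sigma)=\sum\nolimits_{a\in\Sigma^+}a(\nu).
\]
In a factor of type $C$-$BC_n$ in which (R) fails, we choose $\sigma$ with more care. By \ref{kinds}, some $\chi_c$ lies on the wall $\alpha_0=0$ of $C$ which is of the second kind. We take $\sigma$ opposite to $C$ at this $\chi_c$, and such that $\dot\alpha_0=0$ is a wall of $\sigma\Dd$.

Let $a\in\Sigma^+$ be simple, with corresponding indivisible relative root $b$. Put $e=2$ if $2b$ is a root, and $e=1$ otherwise. Among the $a(\nu)$ walls in direction $\sigma a$ which separate $C$ from $w_\sigma C$, let $n$ be the number of those of the first kind. Then $n\le a(\nu)/e$. This is clear if $e=1$. It is also clear if $a(\nu)$ is even, which is the case when $e=2$ and the component of $\nu$ lies in $\Lambda$. In the remaining case, it holds because the first of these walls is $\alpha_0=0$.

Consider the unipotent radical of the Borel subgroup opposite to $B_\sigma$. Let $U'$ be its normal subgroup given by all relative roots other than $-\sigma b$. By \ref{kinds}, $\dim U'y_\sigma=d-a(\bar\mu)/e$. The special fiber of the closure of $U'y_\sigma$ contains the orbit of $x_\sigma$ under $I\cap U'(F)$, which has dimension $d-n$. Therefore $a(\bar\mu)\le en\le a(\nu)$. This holds for all simple $a$, so \eqref{ech} gives
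\[
d=\dim G/P\ \le\ \sum_{\alpha>0}\langle\alpha,\mu\rangle=\sum_{a\in\Sigma^+}a(\bar\mu)\ \le\ \sum_{a\in\Sigma^+}a(\nu)=d .
\]
Equality in the first place means that $\mu$ is minuscule. Equality in the second means that $\bar\mu=\nu$.

\emph{Step 2. The model.} Let $M=M_{\Gg,\mu}$. By Theorem \ref{known}, the map $\psi$ of Corollary \ref{psi} satisfies the assumptions of Lemma \ref{graph}. Take $\theta$ and $\xi=\psi^*\theta$ as there, lifted to equivariant classes.

Over $\bar L$ write $X=\prod X_j$ and $\mu=\sum\mu_j$, according to the absolutely simple factors of $G_\ad$ on which $\mu$ is nontrivial. Each $H^2(X_j)$ is one-dimensional. So the $j$-th component of $\xi|_X$ is $n_j$ times that of $\theta|_X$. Specializing a curve shows that $n_j\in\Q_{>0}$. Put $d_j=\dim X_j$. The equality $\xi^d=\theta^d$ on $X$ says that
\[
\prod\nolimits_j n_j^{d_j}=1 .
\]

On $\bar M$, the class $\theta$ is a positive combination of the $\theta_i$. By \ref{theta} and Theorem \ref{known}, its moment at a $T$-fixed point $y=(y_j)$ of $X$ is ${\rm const}+B\sum\bar y_j$, where $B$ acts on each factor of $V$ by a positive scalar. So the moment of $\xi$ at $y$ is ${\rm const}+B\sum n_j\bar y_j$. The two moments agree at all the points $y_\sigma$. Hence $\sum n_j\bar\mu_j=\sum\bar\mu_j$. Applying the sum of the roots in $\Sigma^+$, we find
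\[
\sum\nolimits_j n_jd_j=\sum\nolimits_j d_j .
\]
The weighted arithmetic and geometric means of the $n_j$ are thus both $1$, so all $n_j=1$. Lemma \ref{graph} now gives $N\simeq M$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{main}]
The generic fiber is a flag variety by Proposition \ref{flag}. If there are no lines, or if (R) fails, then (a) holds by Proposition \ref{ismodel}. So suppose that all $\chi_c$ equal a special vertex $\chi$, and put $\nu=\sum_c\nu_c$.

By \eqref{count}, $\ell(w_\sigma)$ is maximal exactly when $\varepsilon_c(\sigma a)=0$ for all $a$ with $a(\nu)>0$. This means that $\sigma\nu$ lies in the closed chamber spanned by $\chi-C$. That condition determines $\sigma\nu$, and by \eqref{strict} it determines $x_\sigma$. So $\bar N$ is irreducible, and $\psi$ identifies $\bar N^\pf$ with the closure of $I\ff_\sigma$. Every simple affine root which vanishes at $\chi$ is $\le0$ on $\ff_\sigma$. Hence this Schubert variety is stable under the parahoric subgroup of $\chi$, and (b) holds.

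Suppose in addition that $G$ is split. Then the parahoric group scheme $\Gg$ of $\chi$ is reductive. Also $\dim H_ay_\sigma\le1$ for all $a$. By \ref{slice} and \eqref{count}, $a(\nu_c)\le1$ for all $a$ and $c$. So $\chi$ and $\ff_\sigma$ lie in one closed alcove. Therefore $\psi$ identifies $\bar N^\pf$ with $(\Gg_k/Q)^\pf$, where the Weyl group of the parabolic $Q$ is the stabilizer of $\nu$. The class $\sum\xi_c$ is positive on all curves of $X$, hence ample, so this stabilizer is also the Weyl group of $P$. Thus Lemma \ref{graph} applies with $M=\Gg_\OO/\mathcal P$. The points $y_\sigma$ are now all the $T$-fixed points of $X$, so a class in $H^2(X)$ is determined by its moments at them. Hence $\xi=\theta$ on $X$, and $N\simeq M$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{smoothing}]
Admissible loci lift by Theorem \ref{known}. Conversely, a lift $N$ of $Z$ is of Schubert type. So is its normalization, whose special fiber is again reducible. By Theorem \ref{main}, the normalization is a local model $M$. The finite surjection $\bar M^\pf\to Z$ preserves types by \eqref{types}, and $\bar M$ has at most one orbit of each type. So this map is bijective, and hence an isomorphism.
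\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid}]
By assumption the same types occur in $\bar N$ and in $\bar M_{\Gg,\mu}$. Let $c$ be a line of type $s_i$. By Lemma \ref{polytope} and Corollary \ref{psi}, the convex hull of $\chi_c+W_0\nu_c$ equals the convex hull of the points $wq_i$, where $w$ runs over all these types. So the pairs $(\chi_c,\nu_c)$ are the same for $N$ and for $M_{\Gg,\mu}$.

For $M_{\Gg,\mu}$ they can be read off from Theorem \ref{known}. Lines occur exactly in the factors where $\bar\mu$ is nonzero. In such a factor the $\chi_c$ are the vertices of the facet of $\Gg$, and every $\nu_c$ is the component of $\bar\mu$. Proposition \ref{ismodel} now gives the result.
\end{proof}

\end{document}
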